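\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\hLP}{\widehat{\mathcal{LP}}}
\newcommand{\tw}{\operatorname{\mathsf{tw}}}
\newcommand{\var}{\operatorname{\mathsf{var}}}
\newcommand{\Iuf}{I_{\mathsf{uf}}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
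\newtheorem{Assumption}[Theorem]{Assumption}

\title[Twist automorphisms and invariant forms]{Twist Automorphisms and Invariant Forms\\ on Quantum Cluster Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13F60; 17B37; 81T60}

\begin{document}

\begin{abstract}
Let $\cU$ be a skew-symmetrizable quantum upper cluster algebra that admits a green to red sequence, and let $S$ be its Donaldson--Thomas series. We prove that the coefficients of $aS$ decay exponentially for every $a\in\cU$ and every value $0<|v|<1$ of the quantum parameter. This yields a seed-independent bilinear form on $\cU$, which is positive definite for real $v$ and is preserved by all twist automorphisms. The adjoint of left multiplication by a cluster variable is right multiplication by its Donaldson--Thomas twist. Up to sign, the common triangular basis consists of the bar-invariant elements of norm $1+O(v)$. For cluster Poisson algebras we obtain the conjectured convergence and positivity of the infrared formula for Schur indices.
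\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

\subsubsection*{Canonical bases and bilinear forms}
The half of a quantum group comes with a bar involution and a symmetric bilinear form. These two structures determine the canonical basis: up to sign, it consists of the integral bar-invariant elements $b$ with $(b,b)\in1+v\Z[[v]]$, see \cite{Kas} and \cite[Theorem 14.2.3]{Lus}. The form in turn is governed by an explicit rule for the adjoints of the multiplication operators.

Fomin and Zelevinsky \cite{FZ} designed cluster algebras to capture the structure of dual canonical bases. Quantum cluster algebras \cite{BZ} have a bar involution, and the role of the dual canonical basis is played by Qin's common triangular basis \cite{Qin17}. Qin constructed this basis for most cluster algebras of Lie theory \cite{Qin20,Qin24}. Fei and Liu \cite{FL} recently showed that it exists whenever there is a green to red sequence. We know of no construction of the remaining ingredient, an invariant bilinear form, in comparable generality.

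\subsubsection*{Twist automorphisms and Schur indices}
Kimura, Qin and Wei \cite{KQW} extended the twist of a quantum unipotent cell \cite{KO} to general cluster algebras. In particular, a green to red sequence gives an automorphism $\tw$ of Donaldson--Thomas type. It is the inversion of a cluster torus followed by conjugation by a product $S$ of quantum dilogarithms.

Supersymmetric field theory predicts that $\tw$ is the adjoint map for a positive form. C\'ordova and Shao \cite{CS} and C\'ordova, Gaiotto and Shao \cite{CGS} proposed to compute Schur indices by pairing the coefficients of two series $aS$ and $bS$. Gaiotto and Teschner \cite{GT} made the conjectural positivity of these indices the basis of a quantization scheme for complex phase spaces, called Schur quantization. Ambrosino and Gaiotto \cite{AG} developed it for cluster varieties.

All of this rests on the conjecture that the pairing converges, see \cite[(1.21) and (2.17)]{AG}. Multiplying out the dilogarithms produces terms of size $v^{-cn^2}$ in degree $n$, so convergence requires extensive cancellation. For some quivers the pairing diverges \cite{AG}.

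\subsection{Main results}

\subsubsection*{Preliminaries}
Let $\cA\subset\cU$ be the quantum cluster algebra and the quantum upper cluster algebra of a seed, over $\kk=\Z[v^{\pm1}]$ and with frozen variables inverted. The exchange matrix is skew-symmetrizable, and the coefficients and the quantization are arbitrary. Our only assumption is that a green to red sequence exists.

For a seed $t$, let $a_t$ be the Laurent expansion of $a\in\cU$. It lies in a quantum torus with basis $A^m$, $m\in M$, and product $*$. Let $S_t$ be the Donaldson--Thomas series of $t$, and consider
\begin{equation}\label{eq:intro}
\Psi_t(a)=a_t*S_t=\sum_{m\in M}\Psi_t(a)(m)A^m,\qquad
(a,b)=\sum_{m\in M}\Psi_t(a)(m)\,\Psi_t(b)(m).
\end{equation}
Each $\Psi_t(a)(m)$ is a rational function of $v$.

\subsubsection*{Constructions and results}
Our main result is the convergence conjecture (Theorem~\ref{thm:conv}):
\begin{itemize}
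\item For $a\in\cU$ and $0<|v|<1$, the numbers $\Psi_t(a)(m)$ decay exponentially in $m$. The sum $(a,b)$ converges in $\Z((v))$ and on the whole punctured unit disc.
\end{itemize}
The resulting form has the properties known from quantum groups (Theorem~\ref{thm:form}):
\begin{itemize}
\item It does not depend on $t$, and every twist automorphism preserves it.
\item We have $(a*b,c)=(b,c*\tw a)$ for $a\in\cA$ and $b,c\in\cU$. Thus $a\mapsto(a,1)$ is a trace on $\cA$ twisted by $\tw^2$.
\item The bar-invariant $b\in\cU$ with $(b,b)\in1+v\Z[[v]]$ are exactly the elements of the common triangular basis and their negatives.
\end{itemize}
For real $v$ we obtain the Schur quantization (Theorems~\ref{thm:hilbert} and~\ref{thm:X}):
\begin{itemize}
\item The form is positive definite, and each seed identifies the completion of $\cU$ with $\ell^2(M)$. Cluster variables act by essentially normal operators.
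\item The twist automorphisms act unitarily and fix the vector $S_t$. This representation is a holomorphic deformation of their permutation action on tropical points.
\item For cluster Poisson algebras, the Schur indices with arbitrary unitary flavor parameters converge, are positive, and do not depend on the seed.
\end{itemize}

The proof starts at $v=0$. A mutation changes $\Psi_t(a)$ by an orthogonal matrix whose value at $v=0$ is the tropical mutation. A Kazhdan--Lusztig argument then shows that all negative powers of $v$ in $S_t$ cancel. Next, the supports of $\Psi_t(a)$ at the two ends of a green to red sequence lie in opposite cones. This makes $\Psi_t(a)$ a fixed vector of a compact operator, and analytic Fredholm theory carries summability from $v=0$ to the entire disc.

\begin{Remark}[relation to earlier work]
The series $S_t$ and its mutation rule come from \cite{KS,Kel}. Formula \eqref{eq:intro} is that of \cite{CS,CGS,AG}. Its independence of the seed, the adjunction with $\tw$, and the Hilbert space $\ell^2(M)$ appear in \cite{CGS,AG} at a formal level, with convergence assumed. The entries of the orthogonal matrix above are tetrahedron indices \cite{DGG}, and it is used as an intertwiner in \cite{AG}. It is a counterpart of the operators of Fock and Goncharov \cite{FG}, which concern $|v|=1$. As far as we know, convergence was established only where explicit formulas are available, for instance for acyclic seeds. Positive twisted traces on generalized $q$-Weyl algebras were studied in \cite{Kly}.

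The existence of the common triangular basis is the theorem of Fei and Liu \cite[Theorem 2.8]{FL}, and we do not claim it. We construct the basis again in Section~\ref{sec:zero} because we need its relation to $S_t$. The construction uses Lusztig's lemma as in \cite{BZ14,Qin17}, and Qin's method of comparing the seeds $t$ and $t[1]$ \cite{Qin19}.
\end{Remark}

\begin{Remark}[what is not proved]
We prove $(a*b,c)=(b,c*\tw a)$ for $a\in\cA$. It therefore holds for all $a\in\cU$ when $\cA\otimes\Q(v)=\cU\otimes\Q(v)$, as in the acyclic case \cite{BZ} and the Lie-theoretic cases of \cite{Qin24}. We leave open whether it always does. All other statements above hold on the whole of $\cU$. We prove uniqueness of the positive form only among forms bounded by it.
\end{Remark}

\subsection{Contents}
Section~\ref{sec:prelim} fixes notation and recalls the twist of Donaldson--Thomas type. Section~\ref{sec:zero} studies $\Psi_t$ at $v=0$, and Section~\ref{sec:conv} proves convergence. Section~\ref{sec:form} treats the form, the unitary representations, and cluster Poisson algebras. Section~\ref{sec:ex} contains examples.

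\subsection{Convention}
Let $I$ be a finite set, $\Iuf\subset I$ the nonempty set of unfrozen vertices, and $d_k$, $k\in\Iuf$, positive integers. Put $v_k=v^{d_k}$ and $[r]_+=\max(r,0)$. Our $v$ is a negative power of the parameter in \cite{KQW,Qin17}, and our $d_k$ are proportional to the reciprocals of the skew-symmetrizers in \cite{KQW}.

Rational functions of $v$ are expanded at $v=0$. For formal sums with coefficients in $\Z((v))$, the notation $z\equiv z'$ means that every coefficient of $z-z'$ lies in $v\Z[[v]]$. The letters $c,C$ in estimates denote positive constants, which may change from line to line.

\section{Preliminaries}\label{sec:prelim}

\subsection{Seeds and quantum tori}
Fix a lattice $M\simeq\Z^I$, a norm $|\ |$ on $M\otimes\R$, and a skew-symmetric form $\lambda\colon M\times M\to\Z$. The quantum torus $\LP$ has the $\kk$-basis $A^m$, $m\in M$, and the product
\[A^m*A^{m'}=v^{\lambda(m,m')}A^{m+m'}.\]
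We also use the commutative product $A^m\cdot A^{m'}=A^{m+m'}$. The bar involution sends $v$ to $v^{-1}$ and fixes every $A^m$. Let $\iota$ be the automorphism $A^m\mapsto A^{-m}$.

A \emph{seed} $t$ consists of a basis $(f_i)_{i\in I}$ of $M$ and vectors $b_k=\sum_ib_{ik}f_i$, $k\in\Iuf$, with
\[\lambda(f_i,b_k)=\delta_{ik}d_k.\]
This is a compatible pair in the sense of \cite{BZ}. The $b_k$ are linearly independent, and the $k$-th coordinate of $m\in M$ is $m_k=\lambda(m,b_k)/d_k$. Put $A_i=A^{f_i}$ and $Y_k=A^{b_k}$. For a series $F$ in one variable,
\begin{equation}\label{eq:comm}
A^m*F(Y_k)=A^m\cdot F(v_k^{m_k}Y_k),\qquad F(Y_k)*A^m=A^m\cdot F(v_k^{-m_k}Y_k).
\end{equation}

Let $C_t=\sum_k\N b_k$. The formal sums $z=\sum z(m)A^m$, $z(m)\in\Z((v))$, supported in finitely many translates of $C_t$ form a ring $\hLP_t$. We call $z$ \emph{pointed of degree $g$} if it is supported in $g+C_t$ and $z(g)=1$.

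\subsection{Mutation maps}
Fix $k\in\Iuf$. Define
\[
E_k(Y)=\prod_{j\ge0}\frac1{1+v_k^{2j+1}Y}=\sum_{n\ge0}\frac{(-v_kY)^n}{(v_k^2;v_k^2)_n},\qquad
D_r(Y)=\prod_{j=0}^{r-1}\bigl(1+v_k^{2j+1-r}Y\bigr),
\]
where $(q;q)_n=(1-q)\cdots(1-q^n)$ and $D_r=1$ for $r\le0$. The polynomial $D_r$ is bar-invariant. For all $r\in\Z$,
\begin{equation}\label{eq:ED}
D_{-r}(Y)E_k(v_k^rY)=E_k\bigl(v_k^{|r|}Y\bigr),\qquad D_r(Y)=Y^{[r]_+}D_r(Y^{-1}).
\end{equation}

For $\varepsilon=\pm1$, the seed $t'=\mu_k^\varepsilon t$ has $f_i'=f_i$ for $i\ne k$, and
\[
f_k'=-f_k+\sum_j[-\varepsilon b_{jk}]_+f_j,\qquad b_k'=-b_k,\qquad b_j'=b_j+[\varepsilon b_{kj}]_+b_k\quad(j\ne k).
\]
We have $\mu_k^{-\varepsilon}t'=t$. The two signs give seeds that differ by an isometry of $(M,\lambda)$, and all our constructions commute with isometries. Put $e=E_k(Y_k^\varepsilon)^\varepsilon$. By \eqref{eq:comm} and \eqref{eq:ED}, conjugation by $e$ fixes $A_i$ for $i\neq k$ and sends $A^{f_k'}$ to $A^{f_k'}+A^{f_k'+\varepsilon b_k}$. So it is the mutation map of \cite{BZ}.

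The \emph{tropical mutation} for the step $t\to\mu_k^+t$ is the bijection
\[\phi(m)=m+[m_k]_+b_k\]
of $M$. The reverse step has sign $-1$, and its tropical mutation is $\phi^{-1}$. Both maps are Lipschitz and fix $0$.

\subsection{Cluster algebras and twist automorphisms}
We consider all seeds obtained from a given one by sequences of signed mutations. An element $a$ of the quantum upper cluster algebra $\cU$ is a family of elements $a_t\in\LP$ with
\begin{equation}\label{eq:mut}
a_t=e*a_{t'}*e^{-1}\qquad\text{for }t'=\mu_k^\varepsilon t.
\end{equation}
If $m_k\ge0$ for all $k\in\Iuf$, then $A^m$ is the expansion in $t$ of an element of $\cU$ \cite{BZ}. Such elements are the \emph{localized cluster monomials}, and they generate the subalgebra $\cA$. We use two standard facts \cite{DWZ,GHKK,Tran}.
\begin{itemize}
\item A localized cluster monomial is pointed in every seed and is determined by its degree. Its degrees in adjacent seeds are related by the tropical mutation.
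\item (Sign coherence.) For any seed $t_0=t$ and vertices $k_1,\dots,k_N$, there are signs $\varepsilon_s$ such that, with $t_s=\mu_{k_s}^{\varepsilon_s}t_{s-1}$, each $c_s:=\varepsilon_sb_{k_s}(t_{s-1})$ lies in $C_t$.
\end{itemize}
With these signs, the sequence is \emph{green to red} if $b_{\sigma k}(t_N)=-b_k(t)$ for a permutation $\sigma$ of $\Iuf$. Then $d_{\sigma k}=d_k$, and we write $t_N=t[1]$.

\begin{Assumption}[injective-reachability]
Some seed has a green to red sequence.
\end{Assumption}

We keep this assumption throughout. It implies that every seed has such a sequence \cite[Proposition 5.1.4]{Qin17}, \cite{Mul}.

Let $t,t'$ be two seeds. An invertible \emph{variation map} is an isometry $\var$ of $(M,\lambda)$ with $\var b_k(t)=b_{\sigma k}(t')$, where $\sigma$ is a permutation with $d_{\sigma k}=d_k$. By \cite[Section 3]{KQW}, the rule
\begin{equation}\label{eq:twistdef}
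(\eta a)_{t'}=\var(a_t)
\end{equation}
defines an automorphism $\eta$ of $\cU$ that permutes the localized cluster monomials. It is called a \emph{twist automorphism}.

\subsection{The twist automorphism of Donaldson--Thomas type}
For a green to red sequence starting at $t$, define the \emph{Donaldson--Thomas series}
\[S_t=E_{k_1}(A^{c_1})^{\varepsilon_1}*\cdots*E_{k_N}(A^{c_N})^{\varepsilon_N}\in\hLP_t.\]
It is pointed of degree $0$. Its coefficients are rational functions without poles in $0<|v|<1$. By \eqref{eq:mut}, we have $a_t*S_t=S_t*a_{t[1]}$.

\begin{Proposition}\label{prop:tw}
The series $S_t$ depends only on $t$. There is a twist automorphism $\tw$ such that, for all $a\in\cU$ and all seeds $t$,
\begin{equation}\label{eq:tw}
(\tw a)_t*S_t=S_t*\iota(a_t).
\end{equation}
\end{Proposition}

\begin{proof}
The map $-\mathrm{Id}$ is a variation map from $t$ to $t[1]$, as in \cite[Proposition 5.1]{KQW}. The associated twist automorphism $\tw_t$ satisfies \eqref{eq:tw} in the seed $t$. It sends $A_i$ to the localized cluster monomial of degree $-f_i$, so it does not depend on the sequence. If $S$ and $\tilde S$ come from two sequences, then $\tilde S^{-1}*S$ is pointed of degree $0$ and commutes with every $A_i$. Hence it equals $1$.

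Let $t'=\mu_k^+t$. By \eqref{eq:tw}, the images under $\tw_t$ of the cluster variables of $t'$ have degrees $-f_i$ $(i\ne k)$ and $-f_k'-b_k$ in the seed $t$. Applying $\phi$, we find that their degrees in $t'$ are the vectors $-f_i'$. Thus $\tw_t=\tw_{t'}$.
\end{proof}

We put $\Psi_t(a)=a_t*S_t$. Then \eqref{eq:tw} gives
\begin{equation}\label{eq:bimod}
\Psi_t(a*b)=a_t*\Psi_t(b),\qquad\Psi_t(b*\tw a)=\Psi_t(b)*\iota(a_t).
\end{equation}

\section{The Donaldson--Thomas series at $v=0$}\label{sec:zero}

\subsection{Lines}
Fix $t$ and $k$, and write $t'=\mu_k^+t$, $Y=Y_k$, $E=E_k$. A \emph{line} is a coset $\ell=m+\Z b_k$. The integer $r=m_k$ depends only on $\ell$, and we keep the letters $m,r$ for these data. Choose a linear form on $M\otimes\Q$ with value $0$ on $b_k$ and $1$ on the other $b_j$. Its value on $\ell$ is the \emph{height} of $\ell$. The restriction of a formal sum $z$ to $\ell$ is written $z|_\ell$.

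Consider formal sums supported in finitely many translates of $C_t+\Z b_k=C_{t'}+\Z b_k$. Such a support meets finitely many lines below any given height. Let $\cR^+$, $\cR^-$ and $\cR^0$ consist of those sums whose restriction to each line is $A^m$ times, respectively, a Laurent series in $Y$, a Laurent series in $Y^{-1}$, or a Laurent polynomial. These are rings, and $\hLP_t\subset\cR^+$, $\hLP_{t'}\subset\cR^-$.

\begin{Definition}
An element $z\in\cR^0$ is \emph{$k$-regular} if $z':=E(Y)^{-1}*z*E(Y)$ lies in $\cR^0$.
\end{Definition}

The $k$-regular elements form a ring, which contains $a_t$ for every $a\in\cU$. By \eqref{eq:comm} and \eqref{eq:ED}, we have $z'|_\ell=z|_\ell\cdot D_r(Y)/D_{-r}(Y)$. So $z$ is $k$-regular exactly when on every line
\begin{equation}\label{eq:reg}
z|_\ell=A^m\cdot Q(Y)D_{-r}(Y),\qquad z'|_\ell=A^m\cdot Q(Y)D_r(Y)
\end{equation}
for a Laurent polynomial $Q$ over $\Z((v))$.

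\subsection{Change of seeds}
The next lemma is the usual mutation rule for $S_t$, together with a finiteness statement.

\begin{Lemma}\label{lem:S}
There is a $k$-regular element $Z$ with $S_t=Z*E(Y)$ and $S_{t'}=Z'*E(Y^{-1})$. The restriction of $S_t$ to $\Z b_k$ is $E(Y)$.
\end{Lemma}

\begin{proof}
Let $S^0(Y)$ be the restriction of $S_t$ to $\Z b_k$, and put $R(Y)=S^0(v_kY)/S^0(v_k^{-1}Y)$. By \eqref{eq:tw}, the restriction of $(\tw A_k)_t$ to the line through $-f_k$ is $A^{-f_k}\cdot R(Y)$. By \eqref{eq:reg}, $R$ is a polynomial divisible by $1+Y$. Let $A_k'$ be the new cluster variable of $t'$. The restriction of $(\tw A_k')_t$ to the line through $-f_k'$ is $A^{-f_k'-b_k}\cdot(1+Y)/R(Y)$, so $R$ divides $1+Y$. Since $R(0)=1$, we get $R=1+Y$ and $S^0=E$. For the same reason, $S_{t'}$ restricts to $E(Y^{-1})$.

For $i\in\Iuf\setminus\{k\}$, put $F_i=A_i*\tw(A_i)\in\cU$. Then $(F_i)_t*S_t=A_i*S_t*A_i^{-1}$. Since $A_i$ commutes with $Y$, the Laurent polynomial $(F_i)_t-1$ is supported on lines of positive height, and $Z:=S_t*E(Y)^{-1}$ satisfies the same equation as $S_t$. On the line $\ell$ through $\sum_jn_jb_j$, this equation reads
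\begin{equation}\label{eq:rec}
\bigl(v_i^{2n_i}-1\bigr)Z|_\ell=\bigl(((F_i)_t-1)*Z\bigr)\big|_\ell .
\end{equation}
The right side involves $Z$ only on lines of smaller height. If $\ell\ne\Z b_k$, then $n_i\neq0$ for some $i\ne k$. As $Z|_{\Z b_k}=1$, induction on the height gives $Z\in\cR^0$.

Both $Z'=E(Y)^{-1}*S_t$ and $S_{t'}*E(Y^{-1})^{-1}$ are supported in $C_t+\Z b_k$ and restrict to $1$ on $\Z b_k$. Both satisfy \eqref{eq:rec} with $(F_i)_{t'}$ in place of $(F_i)_t$. By the same induction, they lie in $\cR^0$ and are equal.
\end{proof}

\begin{Proposition}\label{prop:line}
Let $z$ be $k$-regular. On each line $\ell$ there is a Laurent polynomial $P$ over $\Z((v))$ such that
\begin{align*}
(z*S_t)|_\ell&=A^m\cdot P(Y)\,E\bigl(v_k^{|r|}Y\bigr),\\
(z'*S_{t'})|_\ell&=A^{\phi(m)}\cdot P(Y)\,E\bigl(v_k^{|r|}Y^{-1}\bigr).
\end{align*}
\end{Proposition}

\begin{proof}
Apply \eqref{eq:reg} to $z*Z$, and call the resulting polynomial $P$. By Lemma~\ref{lem:S} and \eqref{eq:comm}, the two restrictions are $A^m\cdot P(Y)D_{-r}(Y)E(v_k^rY)$ and $A^m\cdot P(Y)D_r(Y)E(v_k^{-r}Y^{-1})$. Now use \eqref{eq:ED}.
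\end{proof}

Note that $E\bigl(v_k^{|r|}Y^{\pm1}\bigr)\equiv1$ for every $r$. So at $v=0$ a change of seeds acts through $\phi$.

\subsection{Bases}
Let $\Phi\colon M\to M$ be the composite of the tropical mutations along a green to red sequence from $t$ to $t[1]$.

\begin{Theorem}\label{thm:basis}
For each seed $t$ and $g\in M$, there is a unique bar-invariant element $L_g^t\in\cU$ with $\Psi_t(L_g^t)\equiv A^g$. The following statements hold.
\begin{enumerate}
\item $L^t_g$ is pointed of degree $g$ in $t$, and $L_g^t=L_{\phi(g)}^{t'}$ for $t'=\mu_k^+t$.
\item $\Phi(g)-g\in C_t$ for all $g\in M$.
\item $L_0^t=1$. Equivalently, $S_t\equiv1$.
\item The set $\mathbf L=\{L_g^t\mid g\in M\}$ is a $\kk$-basis of $\cU$.
\end{enumerate}
\end{Theorem}

\begin{proof}
\emph{Formal solutions.} Fix $k$. We look for $z\in\cR^+$ with bar-invariant coefficients in $\kk$ such that $z*S_t\equiv A^g$.

There is at most one. Suppose that the difference $w$ of two solutions is nonzero. Take a line of least height meeting its support, and the lowest power of $Y$ on this line. The corresponding coefficient of $w$ is also a coefficient of $w*S_t$. So it is nonzero, bar-invariant and in $v\Z[[v]]$, which is impossible.

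We construct a $k$-regular solution supported in $g+C_t$, one line at a time, in order of height. On the line through $g$, take $A^g\cdot D_{-r}(Y)$. Its product with $S_t$ restricts to $A^g\cdot E\bigl(v_k^{|r|}Y\bigr)\equiv A^g$ on that line. Let $z_0$ be the part constructed so far, let $\ell$ be the next line, and write $\ell\cap(g+C_t)=m+\N b_k$. Proposition~\ref{prop:line} attaches to $z_0$ and $\ell$ a polynomial $P(Y)$. Adding $A^m\cdot Q(Y)D_{-r}(Y)$ to $z_0$ replaces $P$ by $P+Q$, and otherwise affects only lines of greater height. Every element of $\Z((v))$ is congruent modulo $v\Z[[v]]$ to a bar-invariant element of $\kk$. So we can choose a bar-invariant $Q\in\kk[Y]$ with $P+Q\equiv0$.

Call the solution $z_g^t$. It lies in $\hLP_t$, so by uniqueness it does not depend on $k$. Hence it is $k$-regular for every $k$. The coefficients of $(z_g^t)'$ are bar-invariant by \eqref{eq:reg}, and Proposition~\ref{prop:line} gives $(z_g^t)'*S_{t'}\equiv A^{\phi(g)}$. Uniqueness for $t'$, which holds in $\cR^-$, now shows
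\begin{equation}\label{eq:zmut}
(z_g^t)'=z^{t'}_{\phi(g)}.
\end{equation}

\emph{Finiteness.} Let $z_0=z_g^t,z_1,\dots,z_N$ be the solutions matched by \eqref{eq:zmut} along the green to red sequence. For either sign $\varepsilon_s$, the element $z_s$ is obtained by multiplying the restriction of $z_{s-1}$ to each coset of $\Z c_s$ by a power series in $A^{c_s}$ with constant term $1$. Since $c_s\in C_t$, every $z_s$ is supported in $g+C_t$ and has $z_s(g)=1$. On the other hand, $z_N$ is pointed of degree $\Phi(g)$ in $t[1]$, and $C_{t[1]}=-C_t$. Therefore
\[g\in\operatorname{supp}z_N\subset(g+C_t)\cap(\Phi(g)-C_t).\]
This proves (2), and shows that $z_N$ has finite support. By \eqref{eq:reg}, a $k$-regular element $z$ has finite support if and only if $z'$ does. So the solutions matched with $z_N$ have finite support in all seeds, and they define an element $L_g^t\in\cU$ satisfying (1). For $g=0$ the intersection above is $\{0\}$, which gives (3).

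\emph{Spanning.} The $L_g^t$ are linearly independent, since they are pointed of distinct degrees. Let $a\in\cU$. There is a unique formal expansion $a_t=\sum\gamma_gz_g^t$, where $\gamma_g\in\kk$ and $g$ runs over $F+C_t$ for a finite set $F$. The restriction of $z_g^t$ to the line through $g$ is $A^g\cdot D_{-r}(Y)$. Since $a_t$ is $k$-regular, \eqref{eq:reg} and induction on the height show that each line contains finitely many $g$ with $\gamma_g\ne0$. We may therefore mutate term by term, and get $a_{t'}=\sum\gamma_gz^{t'}_{\phi(g)}$. Expansions of this kind are unique in $\cR^-$, so this is the expansion of $a_{t'}$ in $\hLP_{t'}$.

Repeating this up to $t[1]$, we find a finite set $F'$ with $\Phi(g)\in F'-C_t$ whenever $\gamma_g\neq0$. By (2), these $g$ lie in the finite set $(F+C_t)\cap(F'-C_t)$.
\end{proof}

\begin{Corollary}\label{cor:tri}
$\mathbf L$ is the common triangular basis of \cite{Qin17}. That is, in addition to Theorem~\ref{thm:basis}, it contains the localized cluster monomials, and in every seed
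\[v^{-\lambda(f_i,g)}A_i*L^t_g\in L^t_{g+f_i}+\sum_{y\in C_t\setminus\{0\}}v\Z[v]\,L^t_{g+f_i+y}.\]
\end{Corollary}

\begin{proof}
Let $A^m$ be a localized cluster monomial of $t$. Then $\lambda(m,y)\ge0$ for $y\in C_t$, so $\Psi_t\bigl(v^{-\lambda(m,g)}A^m*L_g^t\bigr)\equiv A^{g+m}$. For $g=0$ this shows $A^m=L_m^t$. For $m=f_i$, expand the product in $\mathbf L$ and compare the lowest powers of $v$.
\end{proof}

\section{Convergence}\label{sec:conv}

\subsection{Transition matrices}
Let $t'=\mu_k^+t$. For $r\in\Z$, put
\[
\kappa_r(Y)=\frac{E_k\bigl(v_k^{|r|}Y^{-1}\bigr)}{E_k\bigl(v_k^{|r|}Y\bigr)}
=\prod_{i\ge0}\frac{1+v_k^{|r|+2i+1}Y}{1+v_k^{|r|+2i+1}Y^{-1}}=\sum_{j\in\Z}\kappa_{r,j}(v)Y^j .
\]
Define an $M\times M$ matrix by $\cK\bigl(\phi(h)+jb_k,h\bigr)=\kappa_{h_k,j}$, all other entries being zero. To the reverse step we attach the transpose $\cK^{\mathrm T}$. To a mutation sequence we attach the product of the matrices of its steps.

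We have $\kappa_{r,j}\in v^{|j|}\Z[[v]]$. So, modulo any power of $v$, each row and each column of these matrices has finitely many nonzero entries. In particular, they can be multiplied, and they act on arbitrary vectors with entries in $\Z[[v]]$.

\begin{Lemma}\label{lem:K}
Let $\cK$ be the matrix of a mutation sequence from $t$ to $t''$, and let $\Phi$ be the composite of its tropical mutations.
\begin{enumerate}
\item $\cK^{\mathrm T}\cK=\cK\cK^{\mathrm T}=1$, and $\cK\Psi_t(a)=\Psi_{t''}(a)$ for $a\in\cU$.
\item At $v=0$, the matrix $\cK$ is the permutation matrix of $\Phi$.
\item The entries of $\cK$ are holomorphic in $|v|<1$. For each $0<R<1$ there are $c,C$ with
\[|\cK(h',h)|\le Ce^{-c|h'-\Phi(h)|}\qquad\text{for all }h,h'\in M,\ |v|\le R.\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider first a single step $t\to\mu_k^+t$. On each line, $\cK$ is multiplication by $Y^{[r]_+}\kappa_r(Y)$, and transposition replaces $Y$ by $Y^{-1}$. As $\kappa_r(Y)\kappa_r(Y^{-1})=1$, the matrix is orthogonal. The second claim in (1) is Proposition~\ref{prop:line}. It suffices to check it for $a\in\mathbf L$, where all coefficients lie in $\Z[[v]]$. Claim (2) holds since $\kappa_r\equiv1$.

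For $|v|\le R$ and $R^{1/2}\le|Y|\le R^{-1/2}$, we have $\bigl|v_k^{|r|+2i+1}Y^{\pm1}\bigr|\le R^{2i+1/2}$. So $\kappa_r$ is holomorphic there, with a bound independent of $r$. Cauchy's estimate gives $|\kappa_{r,j}|\le CR^{|j|/2}$, which is (3). Since $\phi^{-1}$ is Lipschitz, (3) also holds for the reverse step.

Claims (1) and (2) pass to products. For (3), let $\phi$ be the tropical mutation of one further step. We have $|h''-\phi\Phi(h)|\le|h''-\phi(h')|+C|h'-\Phi(h)|$. It follows that
\[\sum_{h'\in M}e^{-c|h''-\phi(h')|}\,e^{-c|h'-\Phi(h)|}\le C'e^{-c'|h''-\phi\Phi(h)|}\]
for suitable $c',C'>0$. The sums defining the product thus converge uniformly on $|v|\le R$ and satisfy (3).
\end{proof}

\subsection{The convergence theorem}

\begin{Theorem}\label{thm:conv}
Let $t$ be a seed, $L\in\mathbf L$, and $0<R<1$. There are $c,C$ such that
\begin{equation}\label{eq:decay}
|\Psi_t(L)(m)|\le Ce^{-c|m|}\qquad\text{for all }m\in M,\ |v|\le R.
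\end{equation}
Moreover, the order of vanishing of $\Psi_t(L)(m)$ at $v=0$ grows at least linearly in $|m|$. Consequently, for every $a\in\cU$, the coefficients of $\Psi_t(a)$ tend to $0$ in $\Z((v))$, and they decay exponentially, locally uniformly in $0<|v|<1$.
\end{Theorem}

\begin{proof}
Let $L=L_g^t$ and $\psi=\Psi_t(L)$. Each $\psi(m)$ lies in $\Z[[v]]$ by Theorem~\ref{thm:basis}, so it is a rational function holomorphic in $|v|<1$. Let $\cK$ and $\Phi$ belong to a green to red sequence from $t$ to $t[1]$. Fix $R<R'<1$.

\emph{A compact operator.} The vector $\psi$ is supported in $D=g+C_t$, and $\cK\psi=\Psi_{t[1]}(L)$ is supported in $D'=\Phi(g)-C_t$. Let $P$ and $P'$ be the coordinate projections onto $D$ and $D'$. Put
\[G=P'\cK P,\qquad T=G^{\mathrm T}G.\]
Lemma~\ref{lem:K}(1) gives the identity $\psi=T\psi$ of vectors over $\Z[[v]]$.

Choose a linear form $\theta$ with $\theta(b_k)=1$ for all $k$. On $C_t$ it is comparable to the norm. Theorem~\ref{thm:basis}(2) gives $\theta(\Phi(h))\ge\theta(h)$. So, for $h\in D$ and $h'\in D'$,
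\[
\theta(\Phi(h)-h')\ge\theta(h-g)+\theta(\Phi(g)-h')+\theta(g-\Phi(g))\ge c(|h|+|h'|)-C.
\]
By Lemma~\ref{lem:K}(3), the entries of $G$ are at most $Ce^{-c(|h|+|h'|)}$ in absolute value for $|v|\le R'$. Hence
\begin{equation}\label{eq:T}
|T(h',h)|\le Ce^{-c(|h|+|h'|)}\qquad\text{for }|v|\le R'.
\end{equation}
Thus $T(v)$ is a holomorphic family of compact operators on $\ell^2(M)$ for $|v|<R'$. Its Taylor coefficients are integer matrices whose entries tend to $0$, so each of them has finitely many nonzero entries. By Lemma~\ref{lem:K}(2), $\Pi:=T(0)$ is the coordinate projection onto the set $D\cap\Phi^{-1}(D')$, which is therefore finite.

\emph{Continuation from $v=0$.} The operator $T(v)-\Pi$ is compact and vanishes at $v=0$. By the analytic Fredholm theorem \cite[Theorem VI.14]{RS}, $(1-T(v)+\Pi)^{-1}$ is meromorphic in $|v|<R'$ and holomorphic at $0$. The vector $\Pi\psi$ has finitely many nonzero coordinates, all holomorphic. So
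\[u(v)=(1-T(v)+\Pi)^{-1}\,\Pi\psi(v)\]
is a meromorphic function with values in $\ell^2(M)$.

Both $\psi$ and the Taylor series of $u$ at $0$ solve the equation
\[x=\Pi\psi+(T-\Pi)x.\]
Since $T-\Pi$ is divisible by $v$, this equation determines the coefficients of $x$ recursively. Hence $u(m)=\psi(m)$ for every $m$, first near $0$ and then throughout $|v|<R'$. If $u$ had a pole, its leading Laurent coefficient would be a nonzero vector of $\ell^2(M)$. All coordinates of this vector would vanish, because every $\psi(m)$ is holomorphic. So there is no pole, and $\psi=u$ is holomorphic with values in $\ell^2(M)$.

\emph{Decay.} The norm of $\psi(v)$ is now bounded on $|v|\le R$, and $\psi=T\psi$ holds in $\ell^2(M)$. Together with \eqref{eq:T}, this gives \eqref{eq:decay}. By Cauchy's estimate, the coefficient of $v^j$ in $\psi(m)$ is an integer of absolute value at most $CR^{-j}e^{-c|m|}$. It vanishes when this bound is less than $1$, which proves the second claim. The last claim follows from Theorem~\ref{thm:basis}(4).
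\end{proof}

\section{The invariant form}\label{sec:form}

\subsection{The form on $\cU$}

\begin{Definition}
For $a,b\in\cU$, put $(a,b)=\sum_{m\in M}\Psi_t(a)(m)\Psi_t(b)(m)$ and $\tau(a)=(a,1)$.
\end{Definition}

By Theorem~\ref{thm:conv}, the sum converges in $\Z((v))$. It also converges locally uniformly in $0<|v|<1$, to a holomorphic function with this Laurent expansion.

\begin{Theorem}\label{thm:form}
The symmetric form $(\ ,\ )$ has the following properties.
\begin{enumerate}
\item It does not depend on the seed $t$.
\item $(\eta a,\eta b)=(a,b)$ for every twist automorphism $\eta$.
\item For $a\in\cA$ and $b,c\in\cU$, we have $(a*b,c)=(b,c*\tw a)$. In particular,
\[(a,b)=\tau(b*\tw a),\qquad\tau(a*b)=\tau(b*\tw^2a).\]
\item $(L_g^t,L_h^t)\in\delta_{gh}+v\Z[[v]]$, and
\[\mathbf L\sqcup(-\mathbf L)=\bigl\{b\in\cU\bigm|\overline b=b,\ (b,b)\in1+v\Z[[v]]\bigr\}.\]
\end{enumerate}
\end{Theorem}

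\begin{proof}
(1) This follows from Lemma~\ref{lem:K}(1).

(2) Let $\eta$ be given by \eqref{eq:twistdef}. After relabeling, a green to red sequence for $t$ is one for $t'$, and $\var$ matches the vectors $c_s$. So $\var(S_t)=S_{t'}$, and
\begin{equation}\label{eq:etaPsi}
\Psi_{t'}(\eta a)=\var\Psi_t(a).
\end{equation}
Since $\var$ permutes the monomials, the claim follows from (1).

(3) The elements $a$ for which the identity holds for all $b,c$ form a subalgebra. So by (1) we may assume $a_t=A^m$. Put $\psi=\Psi_t(b)$ and $\psi'=\Psi_t(c)$. For every $h\in M$,
\[
(A^m*\psi)(h+m)\,\psi'(h+m)=v^{\lambda(m,h)}\psi(h)\psi'(h+m)=\psi(h)\,(\psi'*A^{-m})(h).
\]
Sum over $h$ and use \eqref{eq:bimod}. The remaining formulas follow from symmetry and $\tw\cA=\cA$. For instance, $(a*b,1)=(\tw a,b)=(1,b*\tw^2a)$.

(4) The first claim follows from $\Psi_t(L_g^t)\equiv A^g$. Let $b=\sum\gamma_gL_g^t\neq0$, and let $v^s$ be the lowest power of $v$ in the $\gamma_g$, occurring with coefficients $n_g\in\Z$. Then $(b,b)\in v^{2s}\bigl(\sum n_g^2+v\Z[[v]]\bigr)$. If $(b,b)\in1+v\Z[[v]]$, then $s=0$ and $\sum n_g^2=1$. If also $\overline b=b$, the $\gamma_g$ are bar-invariant and hence constant. Thus $b=\pm L_g^t$ for some $g$.
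\end{proof}

\subsection{Unitary representations}
Specialize $v$ to a complex number with $0<|v|<1$, and put $\cU_v=\cU\otimes_\kk\C$. Theorem~\ref{thm:conv} gives a map $\Psi_t\colon\cU_v\to\ell^1(M)$. It is injective, because the $\Psi_t(L_g^t)$ are pointed of distinct degrees.

The next lemma uses products of cluster monomials of $t$ and of $t[1]$, as do \cite{Qin17,FL}.

\begin{Lemma}\label{lem:dense}
For $g\in M$ and large $s\in\N$, put $p=s\sum_{k\in\Iuf}f_k$ and
\[a_s=v^{\lambda(g,p)}A^{g+p}*\tw(A^p)\in\cA.\]
Then $\Psi_t(a_s)\to A^g$ as $s\to\infty$, in each of the norms $\sum_m|\psi(m)|e^{C|m|}$.
\end{Lemma}

\begin{proof}
By \eqref{eq:bimod},
\[\Psi_t(a_s)=v^{\lambda(g,p)}A^{g+p}*S_t*A^{-p}=\sum_{y\in C_t}v^{\lambda(g+2p,y)}S_t(y)A^{g+y}.\]
For $y=\sum n_kb_k$, the exponent equals $\sum d_kn_k(g_k+2s)$. The numbers $S_t(y)$ are bounded by Theorem~\ref{thm:conv}, and the claim follows.
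\end{proof}

\begin{Theorem}\label{thm:hilbert}
Let $v$ be real with $0<|v|<1$, and let $\langle\ ,\ \rangle$ be the Hermitian extension of $(\ ,\ )$ to $\cU_v$.
\begin{enumerate}
\item The form is positive definite. For each seed $t$, the map $\Psi_t$ identifies the completion $\cH$ of $\cU_v$ with $\ell^2(M)$. The image of $\cA\otimes\C$ is dense in $\cH$.
\item Left multiplication by a cluster variable $x$ is essentially normal on $\cU_v$. Its adjoint is the closure of right multiplication by $\tw x$.
\item If $\lambda$ is nondegenerate, every bounded Hermitian form on $\cH$ that satisfies the adjunction rule of Theorem~\ref{thm:form}(3) is a multiple of $\langle\ ,\ \rangle$.
\item The group generated by the twist automorphisms acts unitarily on $\cH$ and fixes the vector $1$. On $\ell^2(M)$, these representations belong to a holomorphic family over $|v|<1$. Its member at $v=0$ is the permutation representation on $\mathbf L\simeq M$.
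\end{enumerate}
\end{Theorem}

\begin{proof}
(1) The form is the pullback of the inner product of $\ell^2(M)$ under an injective map. Density follows from Lemma~\ref{lem:dense}.

(2) Choose a seed with $x=A_i$. Let $W_i$ be the operator $A^h\mapsto v^{\lambda(f_i,h)}A^{h+f_i}$ on its maximal domain in $\ell^2(M)$. The weight $v^{\lambda(f_i,h)}$ is invariant under the shift by $f_i$. So $W_i$ is normal, and the finitely supported vectors form a core. Its adjoint is right multiplication by $A^{-f_i}$. The space $\Psi_t(\cU_v)$ lies in the domain of $W_i$. By Lemma~\ref{lem:dense}, its closure in the graph norm contains every $A^g$. So it is a core for $W_i$, and also for $W_i^*$, which has the same graph norm. Now apply \eqref{eq:bimod}.

(3) The form is given by a bounded self-adjoint operator $Z$. The adjunction rule and (2) give $ZW_i^*\subset W_i^*Z$ for all $i\in I$. Taking adjoints gives $ZW_i\subset W_iZ$. So $Z$ preserves the joint eigenspaces of the operators $W_i^*W_i$, which act on $A^h$ by $v^{2\lambda(f_i,h)}$. These eigenspaces are the lines $\C A^h$. Thus $Z$ is diagonal. It commutes with the weighted shifts $W_i$, so it is a scalar.

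(4) By \eqref{eq:etaPsi} and Lemma~\ref{lem:K}, each element $\eta$ of the group satisfies $\Psi_t(\eta a)=\pi_v(\eta)\Psi_t(a)$. Here $\pi_v(\eta)$ is a product of transition matrices and permutation matrices. By Lemma~\ref{lem:K}(3), the absolute row and column sums of each factor are locally bounded in $|v|<1$. So $\pi_v(\eta)$ is a bounded operator that depends holomorphically on $v$. For real $v$ it is unitary by Lemma~\ref{lem:K}(1). For $v\ne0$, Lemma~\ref{lem:dense} shows that it depends only on $\eta$ and is multiplicative in $\eta$. The same then holds at $v=0$ by continuity. Finally, $\eta$ permutes $\mathbf L$ by \eqref{eq:etaPsi} and Theorem~\ref{thm:basis}. Taking $a\in\mathbf L$ and $v=0$ identifies $\pi_0(\eta)$ with this permutation.
\end{proof}

\subsection{Cluster Poisson algebras and Schur indices}
Let $\Gamma\subset M$ be a sublattice containing all $b_k$, and let $\cU_\Gamma\subset\cU$ consist of the elements supported in $\Gamma$. This subalgebra is stable under $\tw$ and has the basis $\{L_g^t\mid g\in\Gamma\}$.

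Every quantum cluster Poisson algebra with a green to red sequence is of this form, whatever the rank of its exchange matrix. Indeed, after adding principal coefficients as in \cite[Section 6.3]{KQW}, the monomial map $p^*$ embeds its quantum torus into $\LP$ and commutes with mutations. We take $\Gamma$ to be the image lattice. Its quantum twist automorphisms are given by \eqref{eq:twistdef} with $\var$ defined only on $\Gamma$. The proofs of Theorems~\ref{thm:form}(2) and~\ref{thm:hilbert}(4) apply to them without change, on $\ell^2(\Gamma)$.

Let $\Gamma_0$ be the radical of $\lambda|_\Gamma$. For $\gamma\in\Gamma_0$, the element $A^\gamma$ is a frozen monomial and is central in $\cU_\Gamma$. A \emph{flavor parameter} is a unitary character $\chi$ of $\Gamma_0$. Setting $A^\gamma=\chi(\gamma)$ sends $\psi\in\ell^1(\Gamma)$ to the function
\[\psi_\chi(m)=\sum_{\gamma\in\Gamma_0}\chi(\gamma)\psi(m+\gamma).\]
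It lies in the Hilbert space $\cH_\chi$ of functions $\xi$ on $\Gamma$ with $\xi(m+\gamma)=\chi(\gamma)^{-1}\xi(m)$ that are square summable on $\Gamma/\Gamma_0$. The Schur index of \cite{CGS,AG} is
\[\mathcal I_\chi(a,b)=\bigl\langle\Psi_t(a)_\chi,\Psi_t(b)_\chi\bigr\rangle,\]
up to the factor $(v^2;v^2)_\infty^{\operatorname{rk}\Gamma/\Gamma_0}$.

\begin{Theorem}\label{thm:X}
Let $v$ be real with $0<|v|<1$, and let $\chi$ be any flavor parameter.
\begin{enumerate}
\item For $a,b\in\cU_\Gamma$, the index converges absolutely and equals $\sum_{\gamma\in\Gamma_0}\chi(\gamma)(A^\gamma*a,b)$. It does not depend on the seed, and it extends holomorphically to $0<|v|<1$.
\item The vectors $\Psi_t(a)_\chi$, $a\in\cU_\Gamma\otimes\C$, are dense in $\cH_\chi$.
\item For $a\in\cU_\Gamma\otimes\C$, we have $\mathcal I_\chi(a,a)>0$ unless the specialized Laurent polynomial $(a_t)_\chi$ is zero.
\end{enumerate}
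\end{Theorem}

\begin{proof}
(1) Both expressions are rearrangements of
\[\sum_{m\in\Gamma}\sum_{\gamma\in\Gamma_0}\chi(\gamma)\,\Psi_t(a)(m)\,\Psi_t(b)(m+\gamma).\]
By Theorem~\ref{thm:conv}, this converges absolutely and locally uniformly in $0<|v|<1$. Independence of the seed follows from Theorem~\ref{thm:form}(1).

(2) The map $\ell^1(\Gamma)\to\cH_\chi$ is continuous. For $g\in\Gamma$, the elements $a_s$ of Lemma~\ref{lem:dense} lie in $\cU_\Gamma$. So the closure contains the vectors $(A^g)_\chi$, and these span a dense subspace.

(3) Multiplication by a Laurent polynomial supported in $\Gamma$, on either side, commutes with $\psi\mapsto\psi_\chi$ and is continuous for pointwise convergence. Suppose that $\Psi_t(a)_\chi=0$. By \eqref{eq:bimod}, for every $b\in\cU_\Gamma$,
\[a_t*\Psi_t(b)_\chi=\Psi_t(a)_\chi*\iota\bigl((\tw^{-1}b)_t\bigr)=0.\]
Take $b=a_s$ with $g=0$, and let $s\to\infty$. We obtain $(a_t)_\chi=0$.
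\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Ranks one and two}
Let $I=\{1,2\}$, $\Iuf=\{1\}$, $b_1=f_2$ and $d_1=1$, and write $q=v^2$. Then $S_t=E_1(A_2)$ and $\tw A_1=A_1^{-1}\cdot(1+A_2)$. Thus $A_1*\tw A_1=1+vA_2$, and
\[
\tau(1+vA_2)=\sum_{n\ge0}\frac{q^n}{(q;q)_n^2}-\sum_{n\ge1}\frac{q^n}{(q;q)_n(q;q)_{n-1}}
=\sum_{n\ge0}\frac{q^{2n}}{(q;q)_n^2}=(A_1,A_1),
\]
in agreement with Theorem~\ref{thm:form}(3).

Now let $\Iuf=\{1,2\}$ and $w=\lambda(b_1,b_2)>0$. The sequence $(1,2)$ is green to red, so $S_t=E_1(Y_1)*E_2(Y_2)$ and
\[
\tau(1)=\sum_{n_1,n_2\ge0}\frac{q^{d_1n_1+d_2n_2+wn_1n_2}}{(q^{d_1};q^{d_1})_{n_1}^2\,(q^{d_2};q^{d_2})_{n_2}^2}.
\]
For $d_1=d_2=w=1$, this is the sum that \cite{CS} relates to a Rogers--Ramanujan series. In that case the sequence $(2,1,2)$ gives a second factorization
\[S_t=E_1(Y_2)*E_1(A^{b_1+b_2})*E_1(Y_1).\]
Here the coefficient of $A^{n(b_1+b_2)}$ receives a term of order $v^{2n-n^2}$, and all such poles cancel. For a general seed there is no evident factorization free of them, and Theorem~\ref{thm:basis}(3) provides the cancellation.

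\subsection{Unipotent cells and surfaces}
For a quantum unipotent cell, $\mathbf L$ is the localized dual canonical basis, up to rescaling \cite{Qin20}. Theorem~\ref{thm:form} makes this basis almost orthonormal for a form defined by the cluster structure alone. The twist of Kimura and Oya \cite{KO} is a twist automorphism \cite{Qin20,KQW}, so it is an isometry.

Goncharov and Shen \cite{GS} constructed green to red sequences for the moduli spaces of framed $\mathrm{PGL}_n$-local systems on a large class of decorated surfaces. For these surfaces, Theorems~\ref{thm:hilbert} and~\ref{thm:X} quantize the complex moduli space on $\ell^2(\Gamma)$. The mapping class group acts there by a unitary representation, with no projective ambiguity, and it fixes the cyclic vector $S_t$.

\begin{thebibliography}{99}

\bibitem{AG} F. Ambrosino and D. Gaiotto, Renormalization group flow in Schur quantization, arXiv:2503.16685.

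\bibitem{BZ} A. Berenstein and A. Zelevinsky, Quantum cluster algebras, \emph{Adv. Math.} \textbf{195} (2005), 405--455.

\bibitem{BZ14} A. Berenstein and A. Zelevinsky, Triangular bases in quantum cluster algebras, \emph{Int. Math. Res. Not.} (2014), arXiv:1206.3586.

\bibitem{CGS} C. C\'ordova, D. Gaiotto and S.-H. Shao, Infrared computations of defect Schur indices, \emph{J. High Energy Phys.} (2016), arXiv:1606.08429.

\bibitem{CS} C. C\'ordova and S.-H. Shao, Schur indices, BPS particles, and Argyres--Douglas theories, \emph{J. High Energy Phys.} (2016), arXiv:1506.00265.

\bibitem{DWZ} H. Derksen, J. Weyman and A. Zelevinsky, Quivers with potentials and their representations II, \emph{J. Amer. Math. Soc.} \textbf{23} (2010), 749--790.

\bibitem{DGG} T. Dimofte, D. Gaiotto and S. Gukov, 3-manifolds and 3d indices, \emph{Adv. Theor. Math. Phys.} \textbf{17} (2013), 975--1076.

\bibitem{FL} J. Fei and T. Liu, Common crystal lattices and upper global bases for quantum cluster algebras, arXiv:2611.38705.

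\bibitem{FG} V. Fock and A. Goncharov, The quantum dilogarithm and representations of quantum cluster varieties, \emph{Invent. Math.} \textbf{175} (2009), 223--286.

\bibitem{FZ} S. Fomin and A. Zelevinsky, Cluster algebras I: Foundations, \emph{J. Amer. Math. Soc.} \textbf{15} (2002), 497--529.

\bibitem{GT} D. Gaiotto and J. Teschner, Schur quantization and complex Chern--Simons theory, arXiv:2406.09171.

\bibitem{GS} A. Goncharov and L. Shen, Donaldson--Thomas transformations of moduli spaces of $G$-local systems, \emph{Adv. Math.} \textbf{327} (2018), 225--348.

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, Canonical bases for cluster algebras, \emph{J. Amer. Math. Soc.} \textbf{31} (2018), 497--608.

\bibitem{Kas} M. Kashiwara, On crystal bases of the $q$-analogue of universal enveloping algebras, \emph{Duke Math. J.} \textbf{63} (1991), 465--516.

\bibitem{Kel} B. Keller, On cluster theory and quantum dilogarithm identities, in \emph{Representations of algebras and related topics}, Eur. Math. Soc., 2011, 85--116.

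\bibitem{KO} Y. Kimura and H. Oya, Twist automorphisms on quantum unipotent cells and dual canonical bases, arXiv:1701.02268.

\bibitem{KQW} Y. Kimura, F. Qin and Q. Wei, Twist automorphisms and Poisson structures, \emph{SIGMA} \textbf{19} (2023), 105, arXiv:2201.10284.

\bibitem{Kly} D. Klyuev, Twisted traces and positive forms on generalized $q$-Weyl algebras, \emph{SIGMA} \textbf{18} (2022), 009.

\bibitem{KS} M. Kontsevich and Y. Soibelman, Stability structures, motivic Donaldson--Thomas invariants and cluster transformations, arXiv:0811.2435.

\bibitem{Lus} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{Mul} G. Muller, The existence of a maximal green sequence is not invariant under quiver mutation, \emph{Electron. J. Combin.} \textbf{23} (2016), P2.47.

\bibitem{Qin17} F. Qin, Triangular bases in quantum cluster algebras and monoidal categorification conjectures, \emph{Duke Math. J.} \textbf{166} (2017), 2337--2442.

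\bibitem{Qin19} F. Qin, Bases for upper cluster algebras and tropical points, \emph{J. Eur. Math. Soc.} \textbf{26} (2024), arXiv:1902.09507.

\bibitem{Qin20} F. Qin, Dual canonical bases and quantum cluster algebras, arXiv:2003.13674.

\bibitem{Qin24} F. Qin, Analogs of the dual canonical bases for cluster algebras from Lie theory, arXiv:2407.02480.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics I: Functional analysis}, Academic Press, 1980.

\bibitem{Tran} T. Tran, $F$-polynomials in quantum cluster algebras, \emph{Algebr. Represent. Theory} \textbf{14} (2011), 1025--1061.

\end{thebibliography}

\end{document}
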